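\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\Ent}{\operatorname{H}}
\DeclareMathOperator{\Exp}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}

\title{Sampling Permutations Takes\\ Inverse-Factorial Many Cell Probes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Each of $n$ output cells may make $d$ adaptive probes to a shared supply of uniform symbols from $[n]$. How large must $d$ be for the output to resemble a uniform permutation? Alekseev, G\"o\"os, Myasnikov, Riazanov, and Sokolov ({\footnotesize STOC 2026}) proved that $(\log n)^{1/2-\eps}$ probes are too few. We determine the answer up to an \emph{additive} $O(\log\log\log n)$. Let $k$ be the largest integer with $k!\le n$. With $k-1$ probes the statistical distance is at least $1-\exp(-n/\log^4 n)$, while with $k+O(\log\log\log n)$ probes it can be polynomially small. The lower bound holds even for sampling the permutation \emph{matrix}, whose hardness was open also for nonadaptive probes. Both bounds extend to larger cells.
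\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Some card shuffles let us find the final position of any one card by inspecting only a few of the random choices that were made. The standard examples are shallow networks of random switches, such as the Thorp shuffle. This paper determines how few inspections any such procedure can make, whether or not it is a network.

\paragraph{Cell-probe model.}
A \emph{decision forest} of depth $d$ is a function $f$ on $[n]^{\N}$ in which every output coordinate is computed by a decision tree that probes at most $d$ input cells. We write $\Delta$ for statistical distance and use boldface for random variables. Logarithms are natural, and $n$ is always assumed to be sufficiently large.

\paragraph{Sampling permutations.}
Let $\bm u\sim[n]^{\N}$ be a uniform input and let $\bm\pi\sim S_n\subseteq[n]^n$ be a uniform permutation.

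\begin{question}\label{q}
At which depth does it become possible to make $\Delta(f(\bm u),\bm\pi)$ small?
\end{question}

Viola~\cite{Vio20} conjectured that constant depth is not enough. This was proved by Alekseev, G\"o\"os, Myasnikov, Riazanov, and Sokolov~\cite{AGMRS}. Their main theorem says that depth $(\log n)^{1/2-\eps}$ forces distance $1-\exp(-n^{\Omega(1)})$. In the other direction, recent work on switching networks shows that depth $O(\log n)$ suffices~\cite{OpenAI,Mir26}.

We show that the answer to Question~\ref{q} is essentially the inverse factorial of $n$.

\begin{theorem}[Main result]\label{thm:main}
Let $k$ be the largest integer with $k!\le n$, so that $k=(1+o(1))\log n/\log\log n$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every decision forest $f\colon[n]^{\N}\to[n]^n$ of depth $d$, where $1\le d<k$, satisfies
\[
\Delta(f(\bm u),\bm\pi)\ \ge\ 1-\exp\Bigl(-\Omega\bigl((1-d/k)^3\, n/d\bigr)\Bigr)\ \ge\ 1-\exp(-n/\log^4 n).
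\]
The same holds for forests $f\colon[n]^{\N}\to\{0,1\}^{n\times n}$ with the permutation matrix of $\bm\pi$ as the target.
\item For every constant $A$ there is a decision forest $f\colon[n]^{\N}\to S_n$ of depth $k+O(\log\log\log n)$ with $\Delta(f(\bm u),\bm\pi)\le n^{-A}$.
\end{enumerate}
\end{theorem}

Part (i) answers three questions from \cite[\S7]{AGMRS}: whether the depth bound can be raised to $\Omega(\log n/\log\log n)$, whether the distance can be raised to $1-\exp(-n^{1-o(1)})$, and whether permutation matrices are hard to sample. A sampler for the matrix only has to decide whether $\pi(i)=y$, with both $i$ and $y$ given. By part (ii), this help saves at most $O(\log\log\log n)$ probes.

\subsection{Probes vs.\ certificates}

Our lower bound is proved in a model that covers both output formats and allows larger cells. From now on the input cells take values in $[q]$, where $n\le q\le\exp(n^{1/10})$, and
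\[
k\coloneqq\max\{j : j!\le q\},\qquad d^*\coloneqq k\cdot\frac{\log n}{\log q}.
\]
For $q=n$ we have $d^*=k$. In general $k\to\infty$, and $k!\ge k^{k/2}$ gives
\begin{equation}\label{eq:k}
k\log k\le 2\log q,\qquad d^*\le k\le\log q\le n^{1/10},\qquad d^*\le\log n .
\end{equation}

View a permutation as a perfect matching between $n$ \emph{rows} and $n$ \emph{columns}, which we call \emph{vertices}. A \emph{term} is a conjunction of conditions ``$u_c=a$'' on distinct cells $c$ of an input $u\in[q]^s$; we say that it \emph{reads} these cells. A \emph{certificate system of width $d$} is a finite list of terms, each reading at most $d$ cells and each labeled with a row--column edge. Its output $M(u)$ is the multiset of labels of the terms satisfied by $u$. The input $u$ is \emph{valid} if $M(u)$ is a perfect matching, with each edge appearing once. The \emph{overlap} of the system is
\[
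\omega\coloneqq 1-\Delta(M(\bm u),\bm\pi)=\sum_{\pi\in S_n}\min\bigl\{\Pr[M(\bm u)=\pi],\,1/n!\bigr\},\qquad \bm u\sim[q]^s .
\]
A depth-$d$ forest reads finitely many cells in total, and it yields a width-$d$ system with the same overlap. For the list format, label each leaf of tree $i$ that outputs $y$ with $(i,y)$. For the matrix format, label each $1$-leaf of tree $(i,y)$ with $(i,y)$. Theorem~\ref{thm:main} is therefore contained in the case $q=n$ of the next two theorems.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $1\le d\le d^*-1$ and $\delta\coloneqq1-d/d^*$. Every certificate system of width $d$ has overlap
\[
\omega\le\exp\Bigl(-\Omega\Bigl(\delta^3\cdot\frac{n\log n}{d\log q}\Bigr)\Bigr).
\]
\end{theorem}

\begin{theorem}[Upper bound]\label{thm:upper}
For every constant $A$ there are decision forests $[q]^{\N}\to S_n$
\begin{enumerate}[noitemsep,label=\textup{(\alph*)}]
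\item of depth $d^*+O(\log\min\{d^*,\log k\})$ and overlap at least $1-n^{-A}$;
\item of depth $d^*+O(1)$ and overlap at least $\exp(-n e^{-d^*/2})$.
\end{enumerate}
\end{theorem}

Part (b) shows that the range of depths forcing distance $1-\exp(-n/\log^{O(1)}n)$ in Theorem~\ref{thm:main} is optimal up to an additive \emph{constant}. For certificate systems of width at most $0.99k$, the exponent $n/d$ is also optimal up to a factor $O(\log d)$:

\begin{proposition}\label{prop:tight}
For $q=n$ and $2\le d\le n$, some certificate system of width $d$ has overlap at least $\exp(-O(n\log d/d))$.
\end{proposition}

\subsection{Other related work}

The complexity of sampling was put forward as a subject by Viola~\cite{Vio12}, who also gave lower bounds against adaptive cell probes for other distributions~\cite{Vio23}. Nonadaptive lower bounds for permutations appear in~\cite{Vio20,YZ24,AGMRS}. Byramji, Kane, Morris, and Ostuni~\cite{BKMO} separate adaptive from nonadaptive sampling almost optimally, using a different distribution.

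For networks of binary switches, Czumaj~\cite{Czu15} achieved depth $O(\log^2n)$. The Thorp shuffle is now known to mix in $\Theta(\log n)$ rounds when $n$ is a power of two~\cite{OpenAI}. The work closest to our upper bound is by Mironov~\cite{Mir26}, who obtains depth $O(\log n)$ by averaging the collision probability of a binary network over a random wiring. We use the same averaging, together with the Fourier method of Diaconis and Shahshahani~\cite{DS81}. Switches on many wires were used for storing permutations in~\cite{MRRR12}, and our rotation layers resemble the rounds of an unbalanced Feistel network~\cite{HR10}.

Our lower bound borrows from~\cite{AGMRS} the idea of freeing a sparse random set of cells and tracking entropy with Shearer's inequality. Describing the effect of deleted cells by a matching between the affected queries is reminiscent of Golynski's lower bound~\cite{Gol09} for data structures that support both $\pi$ and $\pi^{-1}$. The random order in the proof of Lemma~\ref{lem:escape} is modeled on Radhakrishnan's proof of Br\'egman's theorem~\cite{Rad97}.

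\subsection{Succinct data structure lower bounds}

Run the query algorithm of a data structure on uniformly random memory, as in~\cite{Vio12}. If the structure stores every permutation in $s$ cells, the resulting forest has overlap at least $n!/q^s$. Theorem~\ref{thm:lower} then gives the following.

\begin{corollary}
Let $q=2^w$ and $1\le d\le d^*-1$. A data structure that stores $\pi\in S_n$ in $w$-bit cells and answers the queries ``is $\pi(i)=y$?'' with $d$ adaptive probes uses at least $\log_2 n!+\Omega\bigl((1-d/d^*)^3\, n\log n/(dw)\bigr)$ bits.
\end{corollary}

\subsection{Structure}

Section~\ref{sec:tech} explains the ideas and treats samplers that never err. Section~\ref{sec:lower} proves the lower bound assuming two tools, which are established in Section~\ref{sec:predict}. Section~\ref{sec:upper} proves the upper bound assuming two estimates on representations of $S_n$, which are established in Section~\ref{sec:rep}. Section~\ref{sec:open} lists what remains open.

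\section{Techniques}\label{sec:tech}

For a set $T$ of cells, $u_{-T}$ is the restriction of $u$ to the cells outside $T$. We write $u^{c\to a}$ for $u$ with cell $c$ set to $a$. For a valid $u$, the \emph{load} $\ell_c(u)$ is the number of satisfied terms that read $c$. The \emph{block} $V_c(u)$ is the set of the $2\ell_c(u)$ endpoints of their labels. A valid input satisfies exactly $n$ terms, so $\sum_c\ell_c(u)\le nd$.

We use two standard facts about the Shannon entropy $\Ent$.

\begin{fact}[Gibbs' inequality]\label{fact:gibbs}
If $\bm z$ takes values in a finite set $\mathcal Z$ and $w\colon\mathcal Z\to\mathbb{R}_{>0}$, then $\Ent(\bm z)\le\log\sum_{z\in\mathcal Z}w(z)-\Exp\log w(\bm z)$.
\end{fact}

\begin{fact}[Shearer's inequality~\cite{CGFS}]\label{fact:shearer}
Let $\bm z\in[q]^s$. If $\bm S\subseteq[s]$ is independent of $\bm z$ and contains each cell with probability $p$, then $\Ent(\bm z_{\bm S}\mid\bm S)\ge p\Ent(\bm z)$.
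\end{fact}

\subsection{Warm-up: samplers that always output a permutation}

Suppose that every input is valid and that $\bm u$ is uniform. The cells are independent, so $\Ent(M(\bm u))\le\sum_c\Ent(M(\bm u)\mid\bm u_{-c})$; see~\cite[Fact~1]{AGMRS}. Changing cell $c$ keeps all satisfied terms that do not read $c$. The new output is again a perfect matching, so the change can only rematch the block $V_c(u)$. Given $u_{-c}$, there are thus at most $\min\{q,\ell_c(u)!\}$ possible outputs. Since $(\log j!)/j$ is nondecreasing and $k!\le q$,
\begin{equation}\label{eq:rate}
\log\min\{q,j!\}\le j\cdot\frac{\log q}{k}\qquad\text{for all integers }j\ge0 .
\end{equation}
Summing over the cells gives
\[
\Ent(M(\bm u))\le nd\cdot\frac{\log q}{k}=\frac{d}{d^*}\cdot n\log n .
\]
This is where the threshold comes from: a probe is most productive when its cell is shared by about $k$ outputs.

\subsection{What is missing for approximate samplers?}

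Suppose that the overlap is only $e^{-D}$. We can then pass to a distribution on valid inputs whose entropy is within $D$ of the maximum. Such a distribution may be supported on an error-correcting code, so a single cell need not have any freedom. Instead we free a sparse random set $R$ of cells at once.

This creates a new difficulty. We must know the block of $c\in R$ without seeing the cells in $R$, and we cannot afford to describe it: one vertex costs $\log n$, against a budget of $(\log q)/k$ per edge. We show that blocks can be \emph{predicted}. A value of $c$ that produces an edge leaving the block causes a conflict between two terms, and each possible conflict costs some input entropy. So unless $D$ is large, such values are rare, and blocks are stable under resampling.

\subsection{Reaching the threshold}

The warm-up suggests a network in which each cell applies a uniform permutation to about $k$ wires. We connect $d^*+O(1)$ such layers at random. The second moment then controls all representations of $S_n$ except those whose diagram has a very long first row. These need little entropy but large switches. We handle them with layers in which one cell \emph{rotates} $K$ wires. It is enough to let $K$ grow by repeated squaring, starting from $e^{\Omega(d^*)}$. For $q=n$ this takes $O(\log\log\log n)$ steps.

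\section{Proof of the Lower Bound}\label{sec:lower}

In this section and the next, fix a certificate system of width $d\ge1$. Now $\bm u$ denotes a random \emph{valid} input, not necessarily uniform, with
\[
\Ent(\bm u)\ge s\log q-D .
\]
Fix $0<\eps\le1/4$ and put $\rho\coloneqq\eps/d^2$. Let $\bm R\subseteq[s]$ contain each cell independently with probability $\rho$, independently of $\bm u$. Write
\[
\bm M\coloneqq M(\bm u),\qquad \bm Y\coloneqq(\bm R,\bm u_{-\bm R}),\qquad L\coloneqq\Exp\sum_c\min\{\ell_c(\bm u),k\}\le nd .
\]

\subsection{Two tools}

For a valid $u$, a value $a\in[q]$ \emph{escapes} at $(u,c)$ if $u^{c\to a}$ satisfies a term that reads $c$ and whose label has an endpoint outside $V_c(u)$. Let $\eta_c(u)$ be the fraction of values that escape.

\begin{lemma}[Escape lemma]\label{lem:escape}
$\Exp\sum_c\eta_c(\bm u)\le2dD$.
\end{lemma}

For $c\in T\subseteq[s]$, the \emph{pattern} $X^T_c(u)$ consists of the labels of the satisfied terms that read $c$ and no other cell of $T$. It is determined by $u_{-T}$ and $u_c$, and it is a matching when $u$ is valid. A matching is \emph{inside} a vertex set if that set contains all of its endpoints. For $c\in\bm R$ write $\bm X_c\coloneqq X_c^{\bm R}(\bm u)$.

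\begin{lemma}[Prediction lemma]\label{lem:predict}
There are vertex sets $\bm B_c$, $c\in\bm R$, determined by $\bm Y$, with the following properties. Call $c\in\bm R$ \emph{good} if $\bm X_c$ is inside $\bm B_c$ and \emph{bad} otherwise, and put $\bm b_c\coloneqq\min\{|\bm B_c|,2k\}$. Then
\begin{enumerate}[noitemsep,label=\textup{(P\arabic*)}]
\item\label{p:bad} the expected number of bad cells is at most $2\rho dD/\eps^2$;
\item\label{p:size} $\Exp\sum_{c\in\bm R}\bm b_c\le2(1+4\eps)\rho L$.
\end{enumerate}
\end{lemma}

\subsection{The entropy bound}

The two tools give a robust version of the warm-up.

\begin{lemma}\label{lem:entropy}
If $d\le\log q$, then
\[
\Ent(\bm M)\le(1+24\eps)\,\frac{\log q+2}{k}\,nd+\eps n\log n+\frac{15\,d\log q}{\eps^2}\,(D+1).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower} given Lemma~\ref{lem:entropy}]
We may assume that $\omega=e^{-D}>0$. Let $p_\pi$ be the probability that a uniform input produces $\pi$. Choose $\pi$ with probability $\min\{p_\pi,1/n!\}/\omega$, and let $\bm u$ be uniform among the inputs that produce it. Every input has probability at most $e^Dq^{-s}$ and every permutation has probability at most $e^D/n!$. Hence $\Ent(\bm u)\ge s\log q-D$ and $\Ent(\bm M)\ge n\log n-n-D$.

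By \eqref{eq:k}, Lemma~\ref{lem:entropy} applies; take $\eps\coloneqq\delta/50$. Since $q\ge n$, we have $(\log q+2)d/k\le(1-\delta)\log n+2$. The first two summands in the lemma therefore total at most $(1-\delta/2)n\log n+3n$, and so
\[
\frac\delta2\, n\log n-4n\le\frac{16\,d\log q}{\eps^2}\,(D+1).
\]
From $d\le d^*-1$ we get $\delta\ge1/d^*$, hence $\delta\log n\ge(\log q)/k\ge\frac12\log k\ge16$. Thus the left side is at least $\frac\delta4n\log n$, and
\[
D+1\ge\frac{\delta^3}{160000}\cdot\frac{n\log n}{d\log q}.
\]
The right side tends to infinity by \eqref{eq:k}, so the $+1$ can be absorbed.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:entropy}}

\paragraph{First step: freeing a sparse set.}
Fact~\ref{fact:shearer}, applied conditionally on $\bm M$, gives
\[
\Ent(\bm u_{-\bm R}\mid\bm R,\bm M)\ge(1-\rho)\Ent(\bm u\mid\bm M)\ge(1-\rho)\bigl(s\log q-D-\Ent(\bm M)\bigr).
\]
Also $\Ent(\bm u_{-\bm R}\mid\bm R)\le(1-\rho)s\log q$. As $\bm R$ is independent of $\bm M$, the mutual information between $\bm M$ and $\bm Y$ is at most $(1-\rho)(\Ent(\bm M)+D)$. Therefore
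\begin{equation}\label{eq:free}
\rho\Ent(\bm M)\le\Ent(\bm M\mid\bm Y)+D .
\end{equation}

Let $\bm N$ be the set of labels of the satisfied terms that read at least two cells of $\bm R$. Then $\bm M$ is determined by $\bm Y$, $\bm N$, and the patterns $\bm X_c$. We have $\Exp|\bm N|\le n\binom d2\rho^2\le\eps\rho n/2$. Give each edge set $N$ the weight $n^{-2|N|}$. These weights sum to $(1+n^{-2})^{n^2}\le e$, so Fact~\ref{fact:gibbs} gives $\Ent(\bm N)\le\eps\rho n\log n+1$. Hence
\begin{equation}\label{eq:split}
\Ent(\bm M\mid\bm Y)\le\eps\rho n\log n+1+\Ent\bigl((\bm X_c)_{c\in\bm R}\mid\bm Y\bigr).
\end{equation}

\paragraph{Second step: describing one pattern.}
Put $\bm x_c\coloneqq\min\{|\bm X_c|,k\}$.

\begin{claim}\label{cl:one}
Condition on any value of $\bm Y$; this fixes $R$, $B_c$, and $b_c$. Then for every $c\in R$,
\[
\Ent(\bm X_c)\le\frac{\log q+2}{2k}\,b_c+\Exp\Bigl[(b_c-2\bm x_c)\log k+6\log q\cdot\one_{c\text{ bad}}+\frac{\ell_c(\bm u)}q+\eta_c(\bm u)\Bigr].
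\]
\end{claim}

\begin{proof}
Call $c$ \emph{live} if $\bm X_c$ is nonempty with positive probability. We first show that
\begin{equation}\label{eq:one}
\Ent(\bm X_c)\le\frac{\log q+2}{2k}\,b_c+\Exp\bigl[(b_c-2\bm x_c)\one_{c\text{ good}}\bigr]\log k+2\log q\cdot\Pr[c\text{ bad}]+\frac{\one_{c\text{ live}}}q .
\end{equation}
All four summands are nonnegative, since $2\bm x_c\le b_c$ when $c$ is good. This proves \eqref{eq:one} if $c$ is not live. The pattern is a function of $\bm u_c$, so it takes at most $q$ values. This proves \eqref{eq:one} if $b_c=2k$.

In the remaining case $c$ is live and $b_c=|B_c|<2k$. Give each matching $X$ inside $B_c$ the weight $k^{-(b_c-2|X|)}/\lfloor b_c/2\rfloor!$, and give each other possible value of $\bm X_c$ the weight $q^{-2}$. At most $\lfloor b_c/2\rfloor!$ matchings inside $B_c$ have a given set of uncovered vertices. So the total weight is at most
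\[
(1+1/k)^{b_c}+1/q\le\exp(b_c/k+1/q).
\]
By \eqref{eq:rate} we have $\log\lfloor b_c/2\rfloor!\le b_c\log q/(2k)$. Now Fact~\ref{fact:gibbs} gives \eqref{eq:one}.

It remains to compare \eqref{eq:one} with the claim. We have $(b_c-2\bm x_c)\one_{c\text{ good}}\le b_c-2\bm x_c+2k\one_{c\text{ bad}}$, and $2k\log k\le4\log q$. Next suppose that $c$ is live. Then there is a value $a$ such that, for every valid $u$ consistent with the conditioning, $u^{c\to a}$ satisfies a term that reads $c$. Either $\ell_c(u)\ge1$, or $V_c(u)$ is empty and $a$ escapes. In both cases $1/q\le\ell_c(u)/q+\eta_c(u)$.
\end{proof}

\paragraph{Third step: summing over the cells.}
Fix $u$ and $c$, and select $\min\{\ell_c(u),k\}$ satisfied terms that read $c$. For each of them, $c$ is its unique cell in $\bm R$ with probability at least $\rho(1-\rho d)\ge\rho(1-\eps)$. Hence $\Exp\sum_{c\in\bm R}\bm x_c\ge(1-\eps)\rho L$. Together with \ref{p:size}, this gives
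\[
\Exp\sum_{c\in\bm R}(\bm b_c-2\bm x_c)\log k\le10\eps\rho L\log k\le20\eps\rho L\cdot\frac{\log q}k .
\]
By Lemma~\ref{lem:escape} and $q\ge n$,
\[
\Exp\sum_{c\in\bm R}\bigl(\ell_c(\bm u)/q+\eta_c(\bm u)\bigr)\le\rho(d+2dD).
\]
Sum Claim~\ref{cl:one} over $c$ and average over $\bm Y$. The last two displays, \ref{p:bad}, \ref{p:size}, and $L\le nd$ give
\[
\frac1\rho\Ent\bigl((\bm X_c)_{c\in\bm R}\mid\bm Y\bigr)\le(1+24\eps)\frac{\log q+2}k\,nd+\frac{12\,d\log q}{\eps^2}D+d+2dD .
\]
By \eqref{eq:free} and \eqref{eq:split}, $\Ent(\bm M)$ exceeds this by at most $\eps n\log n+(D+1)d^2/\eps$. The lemma follows since $d\le\log q$. \qed

\subsection{Tightness: proof of Proposition~\ref{prop:tight}}

Use one cell for each row, and split the columns into $\lceil n/d\rceil$ intervals of size at most $d$. For an interval $I$ of size $b$, fix a map $\phi_I$ from $I^b$ to the orderings of $I$ that takes each value at least $\lfloor b^b/b!\rfloor\ge b^b/(2\,b!)$ times. For all rows $i_1<\dots<i_b$, all $a\in I^b$, and all $j\in[b]$, include the term $u_{i_1}=a_1\wedge\dots\wedge u_{i_b}=a_b$. Label it with the edge from $i_j$ to the $j$-th element of $\phi_I(a)$.

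An input produces $\pi$ if, for each $I$, the cells of the rows $\pi^{-1}(I)$ hold values in $I$ that $\phi_I$ maps to the correct ordering. Using $b!\le e\sqrt b\,(b/e)^b$, a uniform input does so with probability at least
\[
n^{-n}\prod_I\frac{e^{|I|}}{2e\sqrt d}=(e/n)^n(2e\sqrt d)^{-\lceil n/d\rceil}\ge\frac{(2e\sqrt d)^{-\lceil n/d\rceil}}{n!}.
\]
Summing over $\pi$ gives the stated overlap. \qed

\section{Prediction Lemma}\label{sec:predict}

\subsection{Escapes are rare: proof of Lemma~\ref{lem:escape}}

Reveal the cells of $\bm u$ in some order. A value $a$ is \emph{excluded} at $c$ if no valid input agrees with $\bm u$ on the earlier cells and has $a$ in cell $c$. If a fraction $x$ of the values is excluded, the conditional entropy of $\bm u_c$ is at most $\log((1-x)q)\le\log q-x$. By the chain rule, the expected sum of the excluded fractions is at most $D$, whatever the order.

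Now take a uniformly random order, independent of $\bm u$. Suppose that $a$ escapes at $(u,c)$ through a term $t$ with an endpoint $v\notin V_c(u)$. Let $t'$ be the term satisfied by $u$ whose label covers $v$. It does not read $c$, since $v\notin V_c(u)$. So $t$ and $t'$ are distinct, both are satisfied by $u^{c\to a}$, and no valid input satisfies both. Together they read at most $2d$ cells. With probability at least $1/(2d)$ the cell $c$ comes last among these, and then $a$ is excluded at $c$. Hence $\frac1{2d}\Exp\sum_c\eta_c(\bm u)\le D$. \qed

\subsection{Blocks are stable under resampling}

\begin{claim}\label{cl:stable}
Fix $T\subseteq[s]$. Given $\bm u$, let $\bm u'$ be a fresh sample from the law of $\bm u$ conditioned on $\bm u_{-T}$. Call $c\in T$ \emph{unstable} if $X_c^T(\bm u)$ is not inside $V_c(\bm u')$. The expected number of unstable cells is at most $D+2\Exp\sum_{c\in T}\eta_c(\bm u)$.
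\end{claim}

\begin{proof}
Condition on $\bm u'=u'$. For $z\in[q]^T$, let $g(z)$ be the number of $c\in T$ such that $z_c$ escapes at $(u',c)$. A term contributing to $X^T_c(\bm u)$ reads no cell of $T$ other than $c$, so it is also satisfied by $(u')^{c\to\bm u_c}$. Thus there are at most $g(\bm u_T)$ unstable cells. Moreover,
\[
\sum_{z\in[q]^T}e^{g(z)}=q^{|T|}\prod_{c\in T}\bigl(1+(e-1)\eta_c(u')\bigr).
\]
Fact~\ref{fact:gibbs} with the weights $e^{g(z)}$ gives
\[
\Exp[g(\bm u_T)\mid\bm u'=u']\le|T|\log q-\Ent(\bm u_T\mid\bm u_{-T}=u'_{-T})+2\sum_{c\in T}\eta_c(u').
\]
Average over $\bm u'$, which has the same law as $\bm u$, and use $\Ent(\bm u_T\mid\bm u_{-T})\ge|T|\log q-D$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:predict}}

We apply Claim~\ref{cl:stable} to a set that is $d$ times denser than $\bm R$, so that only a $1/d$ share of the loss $D$ falls on $\bm R$. Let $\tau\coloneqq\eps/d$. Form $\bm T\supseteq\bm R$ by adding each other cell independently with probability $(\tau-\rho)/(1-\rho)\le\tau$. Then $\bm T$ contains each cell independently with probability $\tau$. Draw $\bm u'$ as in Claim~\ref{cl:stable}, and define
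\[
\bm B_c\coloneqq\bigl\{v:\Pr[v\in V_c(\bm u')\mid\bm R,\bm u]\ge1-2\eps\bigr\}.
\]
Since $\bm T\supseteq\bm R$, the conditional law of $(\bm T,\bm u')$ depends only on $\bm Y$. So $\bm B_c$ is determined by $\bm Y$.

\paragraph{Few cells are bad.}
By Claim~\ref{cl:stable} and Lemma~\ref{lem:escape}, the expected number of unstable cells in $\bm T$ is at most $D+4\tau dD\le2D$. Given $(\bm T,\bm u,\bm u')$, each of them lies in $\bm R$ with probability $\rho/\tau$. So the expected number of unstable cells in $\bm R$ is at most $2\rho dD/\eps$.

Now condition on $(\bm R,\bm u)$ and let $c$ be bad. Some term contributing to $\bm X_c$ has an endpoint $v\notin\bm B_c$. With probability more than $2\eps$ we have $v\notin V_c(\bm u')$. With probability at most $\tau d=\eps$ the term reads a second cell of $\bm T$. Hence $c$ is unstable with probability at least $\eps$. This proves \ref{p:bad}.

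\paragraph{The predicted blocks are small.}
Condition on $(\bm R,\bm u)$ and select $\bm b_c\le2k$ vertices of $\bm B_c$. In expectation at least $(1-2\eps)\bm b_c$ of them lie in $V_c(\bm u')$, and never more than $2\min\{\ell_c(\bm u'),k\}$ do. The input $\bm u'$ has the law of $\bm u$ and is independent of $\bm R$. Summing over $c\in\bm R$ and averaging therefore gives $(1-2\eps)\Exp\sum_{c\in\bm R}\bm b_c\le2\rho L$. As $\eps\le1/4$, this proves \ref{p:size}. \qed

\section{Proof of the Upper Bound}\label{sec:upper}

\subsection{The network}

A \emph{layer} consists of disjoint subsets of $[n]$, called \emph{switches}. Each switch has its own input cell and a group $\Gamma$ acting on it. The first $|\Gamma|\lfloor q/|\Gamma|\rfloor$ values of the cell are mapped evenly onto $\Gamma$. On the remaining values the switch is \emph{idle} and applies the identity; this has probability less than $|\Gamma|/q$. We use two kinds of layers.
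\begin{itemize}[noitemsep]
\item A \emph{symmetric layer} has $\lfloor n/(k-2)\rfloor$ switches of size $k-2$, with $\Gamma=S_{k-2}$.
\item A \emph{rotation layer of scale $K$}, where $2\le K\le n^{1/4}$, has $\lfloor n/K\rfloor$ switches of size $K$, with $\Gamma$ generated by a $K$-cycle.
\end{itemize}
Suppose that $p=O(\log n)$ layers apply the permutations $\bm h_1,\dots,\bm h_p$. For a fixed \emph{wiring} $\sigma\in S_n^p$, the network outputs $\bm h_p\sigma_p\cdots\bm h_1\sigma_1$. Following one element through the network takes at most one probe per layer, so this is a decision forest of depth $p$.

Conditioned on the set of idle switches, the $\bm h_j$ are independent and uniform on subgroups $G_j\le S_n$. We call the set of idle switches \emph{typical} if the following hold.
\begin{enumerate}[noitemsep,label=(T\arabic*)]
\item\label{t:sym} For each symmetric layer, $G_j$ is a Young subgroup (the product of the symmetric groups on the parts of a partition of $[n]$) with at most $(1+8/k)n/k$ parts.
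\item\label{t:rot} For each rotation layer of scale $K$, the group $G_j$ is generated by disjoint $K$-cycles and has at most $n/K$ fixed points.
\end{enumerate}
A switch in a symmetric layer is idle with probability at most $2/k^2$. By the Chernoff bound and \eqref{eq:k}, the idle switches of the layer cover at most $4n/k^2$ points, except with probability $\exp(-\Omega(n/k^3))$. In that case the number of parts is at most $n/(k-2)+k+4n/k^2\le(1+8/k)n/k$. A rotation layer has at most one idle switch in expectation, and it has more than $n^{1/4}$ with probability $\exp(-\Omega(n^{1/4}))$. Otherwise it has at most $K(n^{1/4}+1)\le n/K$ fixed points. So the idle set is typical with probability at least $1-\exp(-n^{1/5})$.

\subsection{Averaging over the wiring}

For a partition $\lambda$ of $n$, let $W_\lambda$ be the corresponding irreducible representation of $S_n$, and let $\dim\lambda$ be its dimension. For $G\le S_n$, let $W_\lambda^G$ be the subspace fixed by $G$, and put
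\[
\theta_G(\lambda)\coloneqq\dim W_\lambda^G/\dim\lambda\in[0,1].
\]

\begin{lemma}\label{lem:second}
Let $P_\sigma$ be the law of $\bm h_p\sigma_p\cdots\bm h_1\sigma_1$ for independent uniform $\bm h_j\sim G_j$. For a uniform wiring $\bm\sigma\sim S_n^p$,
\[
\Exp\Bigl[n!\sum_\pi P_{\bm\sigma}(\pi)^2\Bigr]=1+\Xi,\qquad\text{where}\quad\Xi\coloneqq\sum_{\lambda\ne(n)}(\dim\lambda)^2\prod_{j=1}^p\theta_{G_j}(\lambda).
\]
\end{lemma}

\begin{proof}
Let $\varrho$ be the unitary action on $W_\lambda$, and let $\Pi_j$ be the orthogonal projection onto $W_\lambda^{G_j}$. The Fourier transform of $P_\sigma$ at $\lambda$ is $F_\lambda=\Pi_p\varrho(\sigma_p)\cdots\Pi_1\varrho(\sigma_1)$. By Schur's lemma, $\Exp[\varrho(\bm\sigma_j)^*\Pi_j\varrho(\bm\sigma_j)]=\theta_{G_j}(\lambda)I$. Averaging over $\bm\sigma_p,\dots,\bm\sigma_1$ in this order gives $\Exp[F_\lambda^*F_\lambda]=\prod_j\theta_{G_j}(\lambda)\,I$. Now use Plancherel's formula $n!\sum_\pi P_\sigma(\pi)^2=\sum_\lambda\dim\lambda\cdot\operatorname{tr}(F_\lambda^*F_\lambda)$.
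\end{proof}

The \emph{level} of $\lambda$ is $m\coloneqq n-\lambda_1$, and we write $\beta\coloneqq m/n$. At most $2^m$ partitions have level $m$. For a sufficiently large absolute integer constant $t$, set
\[
d_1\coloneqq\Bigl\lceil\frac{\log n}{\log k-1}\Bigr\rceil+t,\qquad\beta_0\coloneqq\frac{e^{-d_1/2}}k .
\]
Stirling's formula gives $k(\log k-1)\le\log q\le k(\log k-1)+O(\log k)$. Since $d^*\le k$, it follows that
\[
d^*\le d_1\le d^*+O(1)\le2k,\qquad\beta_0\ge n^{-1/5}.
\]
The next two lemmas are proved in Section~\ref{sec:rep}.

\begin{lemma}\label{lem:sym}
If $G_1,\dots,G_{d_1}$ are as in \ref{t:sym} and $\lambda$ has level $m\ge1$, then
\[
(\dim\lambda)^2\prod_{j=1}^{d_1}\theta_{G_j}(\lambda)\le\max\{1/8,\ \beta_0/\beta\}^m .
\]
\end{lemma}

\begin{lemma}\label{lem:rot}
If $G$ is as in \ref{t:rot} and $\lambda$ has level $1\le m\le n/K^2$, then $\theta_G(\lambda)\le(e^5/K)^m$.
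\end{lemma}

\subsection{Proof of Theorem~\ref{thm:upper}}

\paragraph{Part (a).}
We may assume that $A$ is a positive integer. Take $d_1$ symmetric layers. Add $10(2A+2)$ rotation layers of each scale $K=2^{2^j}$, $j\in\N$, with $(8\beta_0)^{-1/8}\le K\le n^{1/4}$. Since $\log(1/\beta_0)=\log k+d_1/2$, the number of scales is
\[
O\Bigl(1+\log\frac{\log n}{\log k+d_1}\Bigr)=O(\log\min\{d^*,\log k\}).
\]
So the depth is as claimed.

Fix a typical idle set and a partition $\lambda$ of level $m\ge1$. If $\beta\ge8\beta_0$, then $\lambda$ contributes at most $8^{-m}$ to $\Xi$ by Lemma~\ref{lem:sym}. If $\beta<8\beta_0$, then one of our scales satisfies $\beta^{-1/8}<K\le\beta^{-1/4}$. Lemma~\ref{lem:rot} applies to each layer of this scale. Since $\beta_0\to0$, it gives a factor at most $(e^5\beta^{1/8})^m\le\beta^{m/10}$. Together with Lemma~\ref{lem:sym}, this bounds the contribution of $\lambda$ by $\beta^{(2A+1)m}$. Therefore
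\[
\Xi\le\sum_{m\ge8\beta_0n}4^{-m}+\sum_{1\le m<8\beta_0n}\bigl(2(m/n)^{2A+1}\bigr)^m=O(n^{-2A-1}).
\]
For the last sum, the summand with $m=1$ is $2n^{-2A-1}$, those with $2\le m\le\sqrt n$ are at most $(2n^{-A-1/2})^m$, and the others are at most $4^{-m}$.

By Cauchy--Schwarz and Lemma~\ref{lem:second}, the expected distance of $P_{\bm\sigma}$ from uniform is at most $\sqrt\Xi/2$. The output of the network is a mixture over idle sets, with weights that do not depend on the wiring. By convexity, its expected distance from uniform is at most $O(n^{-A-1/2})+\exp(-n^{1/5})\le n^{-A}$. Some fixed wiring achieves this bound.

\paragraph{Part (b).}
Use the $d_1$ symmetric layers alone. For a typical idle set, Lemma~\ref{lem:sym} gives
\[
\Xi\le\sum_{m\ge1}4^{-m}+\sum_{m\ge1}\frac{(2\beta_0n)^m}{m!}\le e^{2\beta_0n}.
\]
Let $P$ be a distribution on $S_n$ with overlap $\omega(P)$, and let $U=1/n!$. By Cauchy--Schwarz,
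\[
1\le\sum_\pi\frac{P(\pi)U}{P(\pi)+U}\cdot\sum_\pi\frac{P(\pi)(P(\pi)+U)}{U}\le\omega(P)\Bigl(1+n!\sum_\pi P(\pi)^2\Bigr).
\]
Jensen's inequality and Lemma~\ref{lem:second} now give $\Exp\omega(P_{\bm\sigma})\ge1/(2+\Xi)$. Overlap is concave, and the idle set is typical with probability at least $1/2$. So some wiring has overlap at least $1/(4+2e^{2\beta_0n})\ge e^{-3\beta_0n}\ge\exp(-ne^{-d^*/2})$. \qed

\section{Counting Invariant Vectors}\label{sec:rep}

Let $\lambda$ have level $m\ge1$, and let $\bar\lambda$ be the partition of $m$ obtained by deleting its first row. We need the following classical facts; see~\cite[Chapter~7]{Sta99}.
\begin{enumerate}[noitemsep,label=(F\arabic*)]
\item\label{f:hook} $\dim\lambda$ is the number of standard tableaux of shape $\lambda$. It equals $n!$ divided by the product of the hook lengths, and it is at most $\sqrt{n!}$.
\item\label{f:young} For a Young subgroup $G$ with part sizes $\mu_1,\dots,\mu_r$, the dimension of $W_\lambda^G$ is the number of semistandard tableaux of shape $\lambda$ and content $\mu$.
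\item\label{f:content} The number of semistandard tableaux of shape $\bar\lambda$ with entries in $[r]$ is $\frac{\dim\bar\lambda}{m!}\prod_{(i,j)\in\bar\lambda}(r+j-i)$.
\item\label{f:pieri} $W_\lambda$ occurs in the representation induced from $\mathrm{triv}\otimes W_{\bar\lambda}$ on $S_{n-m}\times S_m$ (Pieri's rule).
\end{enumerate}

\begin{claim}\label{cl:dim}
$\dim\lambda\ge\binom nm\dim\bar\lambda\cdot\exp\bigl(-m(1+\log\lambda_1)/\lambda_1\bigr)$.
\end{claim}

\begin{proof}
Let $c_j$ be the height of column $j$ of $\bar\lambda$. By \ref{f:hook},
\[
\frac{\binom nm\dim\bar\lambda}{\dim\lambda}=\prod_{j=1}^{\lambda_1}\Bigl(1+\frac{c_j}{\lambda_1-j+1}\Bigr)\le\exp\Bigl(\sum_{j=1}^{\lambda_1}\frac{c_j}{\lambda_1-j+1}\Bigr).
\]
The $c_j$ are nonincreasing and sum to $m$, while $1/(\lambda_1-j+1)$ increases with $j$. By Chebyshev's sum inequality, the last sum is at most $(m/\lambda_1)(1+\log\lambda_1)$.
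\end{proof}

\subsection{Symmetric layers: proof of Lemma~\ref{lem:sym}}

We bound both $\theta_G(\lambda)$ and $(\dim\lambda)^2$ by products over the boxes of $\bar\lambda$, and then multiply the bounds box by box.

\paragraph{One layer.}
Let $G$ have $r\le(1+8/k)n/k$ parts. By \ref{f:young}, $\theta_G(\lambda)=0$ unless $\lambda$ has at most $r$ rows. Assume that it does, so that $\lambda_1\ge n/r\ge k/2$. A semistandard tableau of given content is determined by its rows below the first. Hence \ref{f:young}, \ref{f:content}, and the AM--GM inequality in each row give
\[
\dim W_\lambda^G\le\frac{\dim\bar\lambda}{m!}\prod_{i\ge2}(r+\lambda_i/2)^{\lambda_i}.
\]
We also have $m!\binom nm\ge n^me^{-\beta m}$, because
\[
\sum_{j=0}^{m-1}\log\frac1{1-j/n}\le n\int_0^\beta\log\frac1{1-x}\,dx=n\sum_{j\ge1}\frac{\beta^{j+1}}{j(j+1)}\le\beta m .
\]
Dividing by the bound of Claim~\ref{cl:dim}, we obtain
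\begin{equation}\label{eq:theta}
\theta_G(\lambda)\le\prod_{i\ge2}\gamma_i^{\lambda_i},\qquad\text{where}\quad\gamma_i\coloneqq e^{\beta+O(\log k/k)}\Bigl(\frac1k+\frac{\lambda_i}{2n}\Bigr).
\end{equation}

\paragraph{The dimension.}
Call a row $i\ge2$ \emph{long} if $\lambda_i>n/k^2$ and \emph{short} otherwise. Let $a$ be the number of boxes in short rows. A standard tableau is determined by the sets of entries of the first row and of each long row, together with the relative order of the remaining entries. By \ref{f:hook},
\[
\dim\lambda\le\frac{n!}{\lambda_1!\,a!\prod_{i\text{ long}}\lambda_i!}\cdot\sqrt{a!}\le\frac{n^m}{\sqrt{a!}\,\prod_{i\text{ long}}\lambda_i!}.
\]
Using $\lambda_i!\ge(\lambda_i/e)^{\lambda_i}$ and $1/a!\le e^m/m^a$, we get
\begin{equation}\label{eq:dim}
(\dim\lambda)^2\le\Bigl(\frac{en}\beta\Bigr)^a\prod_{i\text{ long}}\Bigl(\frac{e^3n^2}{\lambda_i^2}\Bigr)^{\lambda_i}.
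\end{equation}
Multiply \eqref{eq:dim} by $d_1$ copies of \eqref{eq:theta}. It suffices to show that each of the $m$ boxes contributes at most $\max\{1/8,\beta_0/\beta\}$.

\paragraph{Short rows.}
Here $\gamma_i=e^{\beta+O(\log k/k)}/k$. Since $d_1\le2k$, the error factors multiply to at most $k^C$, for an absolute constant $C$ that does not depend on $t$. By the choice of $d_1$ we have $(e/k)^{d_1}\le(e/k)^t/n$. So for $t\ge C+2$, a box in a short row contributes at most
\[
\frac{en}\beta\cdot k^C e^{-(1-\beta)d_1}\Bigl(\frac ek\Bigr)^{d_1}\le\frac{e^{-(1-\beta)d_1}}{\beta k}.
\]
This is at most $2/k\le1/8$ if $\beta\ge1/2$, and at most $\beta_0/\beta$ otherwise.

\paragraph{Long rows.}
Put $x\coloneqq\lambda_i/n\in(1/k^2,1/2]$. Then $\gamma_i\le(e+o(1))(1/k+x/2)\le\min\{0.7,\,5\sqrt x\}$. Use the second bound for four layers and the first for the others. A box in a long row then contributes at most $e^3\cdot5^4\cdot0.7^{d_1-4}$, which is below $1/8$ for $t\ge40$. \qed

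\subsection{Rotation layers: proof of Lemma~\ref{lem:rot}}

The induced representation in \ref{f:pieri} is a direct sum of spaces of dimension $\dim\bar\lambda$, indexed by the $m$-subsets of $[n]$ and permuted accordingly. A $G$-fixed vector is determined by one component from each orbit. Hence $\dim W_\lambda^G\le Q\dim\bar\lambda$, where $Q$ is the number of $G$-orbits on $m$-subsets.

We bound $Q$ by the generating function of all orbits on subsets, evaluated at $z\coloneqq mK/n\le1/K$. A nonempty subset of a $K$-cycle can be rotated to contain a designated point. So each cycle contributes a factor at most $1+z(1+z)^{K-1}\le e^{ez}$. Each fixed point contributes $1+z\le e^z$. There are at most $n/K$ of each, so
\[
Q\le z^{-m}e^{4zn/K}=\Bigl(\frac{e^4n}{mK}\Bigr)^m .
\]
Finally, Claim~\ref{cl:dim} gives $\dim\lambda\ge(n/(em))^m\dim\bar\lambda$, and the lemma follows. \qed

\section{Open questions}\label{sec:open}

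\paragraph{Quantitative improvements.}
Two gaps remain for $q=n$.
\begin{itemize}[noitemsep]
\item Do $k+O(1)$ probes suffice for distance $1\%$? At this depth we only obtain the overlap stated in Theorem~\ref{thm:upper}(b).
\item Does every \emph{decision forest} of depth at most $0.99k$ have overlap $e^{-\Omega(n)}$? This would be optimal, as independent outputs have overlap $n!/n^n\ge e^{-n}$. By Proposition~\ref{prop:tight}, the statement is false for certificate systems, so a proof would have to use the tree structure.
\end{itemize}

\paragraph{Explicit samplers.}
Our wiring is chosen at random. Is there an explicit network of depth $(1+o(1))k$ that samples an almost uniform permutation?

\end{document}
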